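\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\AV}{\mathrm{AV}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Spec}{\operatorname{Spec}}
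\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{connectedness of associated varieties and birational moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove that the associated variety of an irreducible Harish-Chandra module is connected in codimension one, as conjectured by Nishiyama, Trapa, and Wachi \cite{NTW}. Under hypotheses stated below, we also determine the largest connected sets of nilpotent orbits, with no case-by-case analysis, and we realize each of them by an irreducible module.

To be precise, let $G$ be a connected reductive group defined over $\R$, with group of real points $G_\R$ and complexified Cartan involution $\theta$. Put $K=G^\theta$ and $\frg=\frk\oplus\frs$, and identify $\frg$ with $\frg^*$. If $X$ is an irreducible $(\frg,K)$-module, the variety of its annihilator is the closure of one nilpotent orbit $\caO$. We say that $X$ is \emph{attached} to $\caO$. There are finitely many $K$ orbits on $\caO\cap\frs$, all of dimension $d=\frac12\dim\caO$ \cite{KR}, and the associated variety $\AV(X)$ is the union of the closures of some of them \cite[Theorem 8.4]{V2}. The problem is to say which unions occur.

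The \emph{orbit graph} $\Gamma_K(\caO)$ of \cite{NTW} has the $K$ orbits on $\caO\cap\frs$ as vertices. Two of them are joined if their closures share an orbit of dimension $d-1$. The \emph{associated graph} of $X$ is the full subgraph on the vertices contained in $\AV(X)$. Vogan \cite[Theorem 4.6]{V2} showed that if the associated graph has more than one vertex, then each vertex has a boundary orbit of codimension one. His theorem does not say that these boundary orbits are shared. The paper \cite{NTW} computes the orbit graphs of the classical groups from signed tableaux and finds that they are connected when $\caO$ is even. For $\U(p,q)$ it realizes every connected component by an irreducible module. This leaves three questions for a general group:
\begin{enumerate}
\item[(1)] Is the associated graph of an irreducible module connected?
\item[(2)] What are the connected components of $\Gamma_K(\caO)$?
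\item[(3)] Which components are associated graphs of irreducible modules?
\end{enumerate}

Question (1) is the conjecture, and Corollary \ref{c:ntw} answers it affirmatively. Theorem \ref{t:conn} proves more. Connectedness holds for every simple module over every finite-dimensional Lie algebra, and for Harish-Chandra modules it persists in the normalization of $\ol\caO$. The proof builds on Vogan's use of microlocalization, on the purity theorem of Gabber (see \cite{Bj}), and on a construction of Losev \cite{L1}. Its models are Grothendieck's connectedness theorem \cite{SGA} and the local decomposition of holonomic systems in \cite{KK}.

For (2) and (3) we use the idea of Ciubotaru, Nishiyama, and Trapa \cite{CNT}. They lift nilpotent orbits through the moment map of a partial flag variety. Springer representations count the lifts, and birationality of the moment map makes the lift of a generic orbit unique. In Section \ref{s:graph} we choose a birational moment map that is defined over $\R$ and resolves the singularities of $\ol\caO$ in codimension two. It comes from a nilpotent orbit $\caO_L$ of a Levi subgroup $L$, and unique lifting gives a surjection
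\begin{equation}\label{e:b}
b\;:\;K\bs(\caO\cap\frs)\lra L_\R\bs(\caO_L\cap\frl_\R).
\end{equation}
The fibers of $b$ are always connected. They are exactly the components of $\Gamma_K(\caO)$ if $\ol\caO$ is unibranch in codimension two, for instance normal (Theorem \ref{t:graph}). We do not know whether this hypothesis can be dropped.

In Section \ref{s:real} we combine these results with the conormal variety of \cite[Section 2]{CNT}. We show that if $\caO_L$ is special, every fiber of $b$ is the associated graph of an irreducible module. Some hypothesis is needed here, as Example \ref{e:fail} shows. Section \ref{s:ex} also treats even orbits in all types, rigid orbits, and symplectic groups.

\section{connectedness in codimension one}\label{s:conn}

Our goal in this section is Theorem \ref{t:conn}, together with its two corollaries. A variety of pure dimension $d$ is \emph{connected in codimension one} if it cannot be written as $V_1\cup V_2$, where each $V_i$ is a nonempty union of irreducible components and $\dim(V_1\cap V_2)\le d-2$. For a nilpotent orbit $\caO$, put $\partial\caO=\ol\caO\setminus\caO$, and let
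\[
\nu\;:\;\wt\caO=\Spec\C[\caO]\lra\ol\caO
\]
be the normalization. We view $\caO$ as an open subset of $\wt\caO$.

\begin{theorem}\label{t:conn}
Let $\frg$ be a finite-dimensional complex Lie algebra and $M$ a simple $\U(\frg)$-module.
\begin{enumerate}
\item[(a)] $\AV(M)$ is equidimensional and connected in codimension one.
\item[(b)] Suppose that $\frg$ is reductive, that $\Ann M$ has variety $\ol\caO$, and that every irreducible component of $\AV(M)$ meets $\caO$. Then the closure of $\AV(M)\cap\caO$ in $\wt\caO$ is connected in codimension one.
\end{enumerate}
\end{theorem}

The equidimensionality in (a) is Gabber's theorem. We draw the consequences first and prove the theorem afterwards.

\begin{cor}\label{c:ntw}
The associated graph of an irreducible $(\frg,K)$-module $X$ is connected.
\end{cor}

\noindent{\bf Proof.}
By Clifford theory, $X$ is a finite sum of $K$ translates of a simple $\frg$-submodule $M$. Hence $\AV(X)=K\cdot\AV(M)$. The components of $\AV(M)$ are closures of orbits of the identity component $K^0$ on $\caO\cap\frs$. There are finitely many nilpotent $K^0$ orbits on $\frs$, so two components that meet in dimension $d-1$ share an orbit of that dimension. Now apply Theorem \ref{t:conn}(a).
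\qed

\begin{cor}\label{c:irr}
Suppose $\wt\caO$ is smooth in codimension two. If $X$ is attached to $\caO$, then $\AV(X)$ is the closure of a single $K$ orbit.
\end{cor}

\noindent{\bf Proof.}
Take $M$ as in the last proof. The involution $-\theta$ of $\ol\caO$ lifts to $\wt\caO$. The closures in $\wt\caO$ of the $K^0$ orbits on $\caO\cap\frs$ are irreducible components of its fixed locus. If $\AV(M)$ is reducible, Theorem \ref{t:conn}(b) shows that two of these components meet over a $K^0$ orbit of dimension $d-1$. By \cite{KR} that orbit lies in a $G$ orbit of dimension $2d-2$, over which $\wt\caO$ is smooth. This is impossible, since the fixed locus of an involution of a smooth variety is smooth.
\qed

\medskip
Both proofs also apply to finite covers of $G_\R$.

\begin{example}\label{e:path}
Let $G_\R=\Sp(2n,\R)$ and let $\caO$ have partition $2^n$. The vertices are indexed by signatures $(p,n-p)$, and the edges join consecutive values of $p$; see the closure diagram in \cite[Section 5]{CNT}. Every vertex has a boundary orbit of codimension one, so Vogan's criterion excludes nothing. Corollary \ref{c:ntw} says that the values of $p$ occurring in $\AV(X)$ form an interval.
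\end{example}

We turn to the proof. A \emph{filtered algebra} will mean an algebra $A=\bigcup_{i\in\mathbb Z}A_i$ such that each $A_i$ is finite-dimensional, $A_i=0$ for $i\ll0$, and $\gr A$ is commutative and finitely generated. A filtration of an $A$-module $N$ is \emph{good} if it is bounded below and $\gr N$ is finitely generated. The support of $\gr N$ in $\Spec\gr A$ is then denoted $V_A(N)$, and its dimension is called the dimension of $N$. A good filtration is \emph{pure} if all associated primes of $\gr N$ have the same dimension.

We need Grothendieck's finiteness theorem (\cite[Expos\'e VIII]{SGA}, \cite[Theorem 9.5.2]{BrS}). Let $E$ be a finitely generated module over a finitely generated commutative $\C$-algebra $S$, and let $Z\subset\Spec S$ be closed. Then the local cohomology $H^i_Z(E)$ is finitely generated for all $i\le k$, provided that
\begin{equation}\label{e:fin}
\operatorname{depth}E_\frq+\operatorname{codim}\bigl(Z\cap V(\frq),V(\frq)\bigr)>k
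\qquad\text{for all }\frq\in\operatorname{supp}E\setminus Z.
\end{equation}
For $k=1$ only associated primes need to be checked, and it follows that $H^0(\Spec S\setminus Z,E)$ is finitely generated.

Next we recall microlocalization. Let $\mathsf A=\bigoplus A_i\hbar^i$ be the Rees algebra, and let $\mathsf N$ be the Rees module of a good filtration of $N$. Every inner derivation of $\mathsf A/\hbar^n$ is nilpotent, so the powers of any element form an Ore set. Ore localization makes $\mathsf N/\hbar^n$ into a sheaf on $\Spec\gr A$, which is an iterated extension of $n$ copies of $\gr N$. For a conical open set $\Omega$, put
\[
\mathsf N(\Omega)=\varprojlim_n H^0(\Omega,\mathsf N/\hbar^n),
\]
with the limit taken in each degree separately. Left exactness gives an exact sequence
\[
0\lra\mathsf N(\Omega)\stackrel{\hbar}{\lra}\mathsf N(\Omega)\lra H^0(\Omega,\gr N).
\]
Thus $\mathsf N(\Omega)$ is the Rees module of a filtered $A$-module $N(\Omega)$, and
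\begin{equation}\label{e:gr}
\gr N(\Omega)\subset H^0(\Omega,\gr N).
\end{equation}
The natural map $N\to N(\Omega)$ induces restriction of sections on $\gr N$. Suppose the right side of \eqref{e:gr} is finitely generated. Then it vanishes below some degree, and every $H^0(\Omega,\mathsf N/\hbar^n)$ vanishes below the same degree. In that case the filtration of $N(\Omega)$ is good.

\begin{prop}\label{p:split}
Suppose $N$ has dimension $d$ and admits a pure filtration. Suppose $V_A(N)=V_1\cup V_2$, where the $V_i$ are unions of components and $\dim(V_1\cap V_2)\le d-2$. Then $N$ embeds in a sum $N_1\oplus N_2$ of finitely generated $A$-modules with $V_A(N_i)\subset V_i$.
\end{prop}

\noindent{\bf Proof.}
Let $\Omega_1$ be the complement of $V_2$ and $\Omega_2$ the complement of $V_1$. Using the pure filtration, put $N_i=N(\Omega_i)$. The associated primes of $\gr N$ in $\Omega_i$ are the generic points of $V_i$, so \eqref{e:fin} holds with $k=1$. Hence $H^0(\Omega_i,\gr N)$ is finitely generated, and it is supported on $V_i$. By \eqref{e:gr}, $N_i$ is finitely generated and $V_A(N_i)\subset V_i$. The kernel of $\gr N\to\gr N_1\oplus\gr N_2$ is supported on $V_1\cap V_2$, so it vanishes by purity.
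\qed

\medskip
The sets $\Omega_i$ may contain boundary orbits of codimension one. An embedded component of $\gr N$ along such an orbit could destroy finite generation, and this is why we need pure filtrations. For $A=\U(\frg)$ the next result is known \cite{Bj}; we include the argument.

\begin{prop}\label{p:pure}
Let $\U(\frg)\to A$ be a map of filtered algebras such that $\gr A$ is finite over $S(\frg)$. Let $N\neq0$ be a finitely generated $A$-module whose nonzero $\U(\frg)$-submodules all have the same dimension $d$. Then $N$ has a pure filtration as an $A$-module.
\end{prop}

\noindent{\bf Proof.}
Write $U=\U(\frg)$, $S=S(\frg)$, and $j=\dim\frg-d$. First suppose $A=U$, and choose any good filtration of $N$. The sequence $0\to\mathsf U\stackrel{\hbar}{\to}\mathsf U\to S\to0$ gives an exact sequence
\[
\Ext^{j-1}_S(\gr N,S)\to\Ext^j_{\mathsf U}(\mathsf N,\mathsf U)\stackrel{\hbar}{\to}\Ext^j_{\mathsf U}(\mathsf N,\mathsf U)\to\Ext^j_S(\gr N,S).
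\]
The first term is zero. The last is $\operatorname{Hom}_S(\gr N,S/(f_1,\dots,f_j))$ for a regular sequence $f_1,\dots,f_j$ annihilating $\gr N$, so its associated primes have dimension $d$. Hence $N^*=\Ext^j_U(N,U)$ has a pure filtration of dimension $d$, or is zero. The same then holds for $N^{**}=\Ext^j_U(N^*,U)$. By the biduality spectral sequence, the kernel of $N\to N^{**}$ is built from subquotients of the modules $\Ext^q_U(\Ext^q_U(N,U),U)$ with $q>j$. These have dimension at most $\dim\frg-q<d$. So $N$ embeds in $N^{**}$, and the induced filtration is pure.

In general, let $\mathsf P\subset N[\hbar,\hbar^{-1}]$ be the Rees module of a pure filtration over $U$. Let $\mathsf N$ be that of a good filtration over $A$. The latter is also good over $U$, so after a shift we have $\mathsf N\subset\mathsf P$. Consider the finitely generated graded $\mathsf A$-modules $\mathsf N'$ with
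\[
\mathsf N\subset\mathsf N'\subset N[\hbar,\hbar^{-1}],\qquad\dim(\mathsf N'/\mathsf N)<d.
\]
By purity, $N[\hbar,\hbar^{-1}]/\mathsf P$ has no nonzero submodule of dimension less than $d$. So every $\mathsf N'$ lies in $\mathsf P$, and we may choose a maximal one. Let $T$ be the largest submodule of $\mathsf N'/\hbar\mathsf N'$ of dimension less than $d$, and let $\mathsf T\subset\mathsf N'$ be its preimage. Then $\hbar^{-1}\mathsf T$ belongs to our family and contains $\mathsf N'$. Hence $T=0$, and $\mathsf N'$ defines a pure filtration.
\qed

\medskip
For part (b) we enlarge $\U(\frg)/\Ann M$ to an algebra that separates the branches of $\ol\caO$. The algebra is of the kind used in \cite{L1}. What we have to determine is its associated graded spectrum.

\begin{prop}\label{p:alg}
Let $\frg$ be reductive, let $I$ be a primitive ideal with variety $\ol\caO$, and put $B=\U(\frg)/I$. There is an injective map of filtered algebras $B\to A$ such that $\gr A$ is finite over $S(\frg)$, $\AV(A/B)\subset\partial\caO$, and $\Spec\gr A$ is homeomorphic to $\wt\caO$ over $\ol\caO$.
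\end{prop}

\noindent{\bf Proof.}
Put $\Omega=\frg^*\setminus\partial\caO$, $A=B(\Omega)$, and $C_1=H^0(\Omega,\gr B)$. The associated primes of $\gr B$ are $G$ stable, and $\partial\caO$ has codimension at least two in $\ol\caO$. So $C_1$ is finite over $S(\frg)$, and hence so is its subalgebra $\gr A$. The cokernel of $\gr B\to C_1$ is supported on $\partial\caO$, so the cokernel of $B\to A$ has its variety in $\partial\caO$. The image of $B$ therefore has variety $\ol\caO$. Proper quotients of $B$ have smaller dimension \cite{BK}, so $B\to A$ is injective.

Let $C_n\subset C_1$ be the image of $H^0(\Omega,\mathsf B/\hbar^n)$. All graded pieces are finite-dimensional, so $\gr A=\bigcap_nC_n$. The square-zero extension $\mathsf B/\hbar^{n+1}\to\mathsf B/\hbar^n$ has a connecting map
\[
\delta_n\;:\;H^0(\Omega,\mathsf B/\hbar^n)\lra H:=H^1(\Omega,\gr B),
\]
which is a derivation vanishing on the image of $\mathsf B$. Let $D_n$ be its image, and put $D_0=0$. The kernel of the map to $C_n$ is $\hbar H^0(\Omega,\mathsf B/\hbar^{n-1})$, and $\delta_n$ carries this kernel onto $D_{n-1}$. The Leibniz rule shows that $D_{n-1}$ is a $C_n$-submodule of $H$. We obtain a derivation $C_n\to H/D_{n-1}$ with kernel $C_{n+1}$, and an isomorphism of $S(\frg)$-modules
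\begin{equation}\label{e:CD}
C_n/C_{n+1}\simeq D_n/D_{n-1}.
\end{equation}

We claim that the chain $C_n$ stabilizes. Let $Z$ be the union of the orbits of codimension at least four in $\ol\caO$. The cokernel of $\gr B\to C_1$ has finite length at the generic point of each orbit of codimension two, so the chain stabilizes at those points. All the supports are $G$ stable. By \eqref{e:CD} there is therefore an $m$ with
\[
D_n/D_m\subset H^0_Z(H/D_m)\qquad(n\ge m).
\]
It is enough to show that the right side is finitely generated. This follows once $H^1_Z(D_m)$ and $H^0_Z(H)$ are.

The associated primes of $D_m$ outside $Z$ are generic points of orbits of codimension two. So \eqref{e:fin} holds for $D_m$ with $k=1$. Next, $H^i_{\partial\caO}(C_1)$ is zero for $i=0,1$ and equals $H$ for $i=2$. Hence $H^0_Z(H)=H^2_Z(C_1)$. Let $\frq\notin Z$ have codimension $c$ in $\ol\caO$. The depth of $C_1$ at $\frq$ is at least $\min(c,2)$: on $\caO$ the module is Cohen--Macaulay by homogeneity, and on $\partial\caO$ we use the vanishing just noted. The codimension term in \eqref{e:fin} is at least $\max(1,4-c)$. So \eqref{e:fin} holds for $C_1$ with $k=2$, and the claim is proved.

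Now let $C'\subset C$ be any finite extension of finitely generated commutative algebras in which $C'$ is the kernel of a derivation of $C$. Then $\Spec C\to\Spec C'$ is a homeomorphism. Indeed, let $\widehat{C'}$ be the completion at a maximal ideal. The derivation is $C'$-linear, so it extends to $C\otimes_{C'}\widehat{C'}$, and by flatness its kernel there is $\widehat{C'}$. Derivations kill idempotents, so $C\otimes_{C'}\widehat{C'}$ is local. Thus our finite map is bijective on closed points.

Applying this to $C_{n+1}\subset C_n$, we find that $\Spec\gr A$ is homeomorphic to $\Spec C_1$. Finally, the sheaf $\gr B$ on $\Omega$ is obtained from the structure sheaf of $\caO$ by finitely many square-zero extensions, given by the powers of its nilradical. Their connecting maps show in the same way that the image of $C_1\to\C[\caO]$ is reached from $\C[\caO]$ by taking kernels of derivations finitely many times. The kernel of $C_1\to\C[\caO]$ is nilpotent. So $\wt\caO\to\Spec C_1$ is a homeomorphism as well.
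\qed

\medskip
\noindent{\bf Proof of Theorem \ref{t:conn}.}
Let $d$ be the dimension of $M$. By Proposition \ref{p:pure}, $M$ has a pure filtration, so $\AV(M)$ is equidimensional. If it were disconnected in codimension one, Proposition \ref{p:split} would embed $M$ in $N_1\oplus N_2$ with $\AV(N_i)\subsetneq\AV(M)$. Being simple, $M$ would embed in one summand, which is absurd. This proves (a).

For (b), take $B\subset A$ as in Proposition \ref{p:alg} with $I=\Ann M$. Let $J\subset B$ be the left annihilator of $A/B$. Since $A/B$ is finitely generated on the right, $B/J$ embeds in a finite sum of copies of $A/B$. Hence $J\ne0$, and so $JM\ne0$. The kernel of $M\to A\otimes_BM$ is the image of $\Tor_1^B(A/B,M)$, which is killed by $J$. Since $M$ is simple, this kernel is zero.

Choose $i$ with $A=A_iB$. The space $A_i$ is stable under $\operatorname{ad}\frg$, and $A\otimes_BM$ is a quotient of the $\frg$-module $A_i\otimes M$. So it has the same associated variety as $M$. Let $T$ be its largest $\frg$-submodule of dimension less than $d$. Then $AT$ is a quotient of $A_i\otimes T$, so $AT=T$. The $A$-module $N=(A\otimes_BM)/T$ contains $M$, and it has a pure filtration by Proposition \ref{p:pure}.

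View $V_A(N)$ inside $\wt\caO$. It has pure dimension $d$ and maps finitely onto $\AV(M)$. Every component of $\AV(M)$ meets $\caO$, so $V_A(N)$ is the closure of $\AV(M)\cap\caO$. If this closure were disconnected in codimension one, Proposition \ref{p:split} would again embed $M$ in some $N_i$. Then $\AV(M)\subset\nu(V_i)\subsetneq\AV(M)$, a contradiction.
\qed

\section{components of the orbit graph}\label{s:graph}

In this section we construct the map \eqref{e:b} and prove Theorem \ref{t:graph}, which describes its fibers. A \emph{real form} of $\caO$ is a $G_\R$ orbit on $\caO\cap\frg_\R$. The Kostant--Sekiguchi correspondence matches the real forms with the vertices of $\Gamma_K(\caO)$, and it preserves closure relations \cite{BS}. So two real forms are joined exactly when their closures share a point whose $G$ orbit has codimension two in $\ol\caO$.

Let $P$ be a parabolic subgroup, possibly $G$ itself, with Levi factor $L$ and Lie algebra $\frl\oplus\fru$. Let $\caO_L\subset\frl$ be a nilpotent orbit. Put $\caP=G/P$ and
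\[
Y^\circ=G\times_P(\caO_L+\fru)\subset\caP\times\frg.
\]
Let $Y\supset Y^\circ$ be the normalization of $G\times_P(\ol{\caO_L}+\fru)$. The moment map $\mu:Y\to\frg$ is proper, and its image is the closure of the induced orbit. For $\caO_L=0$ this is the moment map of $T^*\caP$ studied in \cite{CNT}.

\begin{defn}
The pair $(P,\caO_L)$ is a \emph{resolving datum} for $\caO$ if
\begin{enumerate}
\item[(i)] $P$, $L$, and $\caO_L$ are stable under complex conjugation;
\item[(ii)] $\mu$ maps $Y$ birationally onto $\ol\caO$;
\item[(iii)] the normalization of $\ol{\caO_L}$ is smooth in codimension two.
\end{enumerate}
\end{defn}

Given such a datum, (ii) identifies $\caO$ with the open $G$ orbit in $Y^\circ$. Since $G_\R$ acts transitively on $\caP(\R)$, the real manifold $Y^\circ(\R)$ is the disjoint union of the open subsets
\begin{equation}\label{e:Yomega}
Y_\omega=G_\R\times_{P_\R}(\omega+\fru_\R),
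\end{equation}
where $\omega$ runs over the real forms of $\caO_L$. Each real form of $\caO$ lies in exactly one $Y_\omega$, and we define its image under $b$ to be $\omega$. In other words, $b^{-1}(\omega)$ consists of the real forms of $\caO$ that meet $\omega+\fru_\R$.

\begin{theorem}\label{t:graph}
Suppose $\caO$ meets $\frg_\R$.
\begin{enumerate}
\item[(a)] There is a resolving datum for $\caO$.
\item[(b)] For every resolving datum, $b$ is surjective and its fibers are connected in $\Gamma_K(\caO)$.
\item[(c)] Suppose $\ol\caO$ is unibranch in codimension two, that is, $\nu$ is injective over every orbit of codimension two. Then the fibers of $b$ are the connected components of $\Gamma_K(\caO)$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.}
For (a) we use the following results of Losev \cite[Section 4]{L2} and Namikawa \cite{N2}. The orbit $\caO$ is birationally induced from a birationally rigid orbit $\caO_0$ of a Levi subgroup $L_0$, and the pair $(L_0,\caO_0)$ is unique up to conjugacy. The group $W_0=N_G(L_0,\caO_0)/L_0$ is the Namikawa Weyl group of $\wt\caO$. It acts faithfully as a reflection group on the real span of the central cocharacters of $L_0$, and it is trivial exactly when $\wt\caO$ is smooth in codimension two.

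By uniqueness, we can compose complex conjugation with an inner automorphism to get an antiholomorphic automorphism $\tau$ preserving $(L_0,\caO_0)$. After adjusting by $W_0$, we may assume that $\tau$ preserves an open chamber of $W_0$. Then $\tau^2$ acts by an element of $W_0$ preserving that chamber, hence trivially. So the chamber contains a $\tau$-fixed cocharacter $\chi$. Let $P$ and $L$ be the parabolic and Levi subgroups defined by $\chi$, and let $\caO_L$ be induced from $\caO_0$.

Degrees multiply under induction in stages. So the inductions from $\caO_0$ to $\caO_L$ and from $\caO_L$ to $\caO$ are both birational, which gives (ii). The group $N_L(L_0,\caO_0)/L_0$ is the stabilizer of $\chi$ in $W_0$. It is trivial, which gives (iii). Since $\tau$ preserves $(P,\caO_L)$, complex conjugation preserves $Y^\circ\subset\caP\times\frg$. The unique point of $Y^\circ$ over a real point of $\caO$ is therefore real. Thus $\caP$ has a real point, and a conjugate of our datum satisfies (i).

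For (b), fix $\omega$. The set $\caO\cap Y_\omega$ is dense in $Y_\omega$, so $b^{-1}(\omega)$ is nonempty. By \cite[Proposition 1.2]{Lu}, the fibers of $Y^\circ$ over an orbit $\caO'$ have dimension at most $\frac12(\dim\caO-\dim\caO')$. Hence the part of $Y^\circ$ lying over orbits of codimension at least four is a closed subvariety of codimension at least two. Remove its real points from $Y_\omega$, and call the result $Y'_\omega$. By \eqref{e:Yomega}, $G_\R$ permutes the connected components of $Y_\omega$ transitively. We removed a set of real codimension at least two, so the same is true of $Y'_\omega$.

Divide $b^{-1}(\omega)$ into two nonempty parts. Their closures in $Y'_\omega$ are $G_\R$ stable and cover $Y'_\omega$, so they have a common point $y$. Real forms of $\caO$ are open in $Y^\circ(\R)$, so $y\notin\caO$. Thus $\mu(y)$ lies in an orbit of codimension two, and an edge joins the two parts. This proves (b).

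For (c), we must show that adjacent real forms have the same image under $b$. Let $x$ be a common point of their closures, lying in an orbit of codimension two. Let $F=\mu^{-1}(x)\subset Y$, with its reduced structure. By properness, the closure in $Y(\R)$ of each of the two real forms meets $F(\R)$.

By (iii), $Y$ is smooth in codimension two. Its singular locus is $G$ stable, so $Y$ is smooth over all orbits of codimension at most two. In particular $F$ lies in the smooth locus $Y^{\mathrm{sm}}$. The complement of $Y^\circ$ in $Y$ has codimension at least two. So the locally constant function on $Y^\circ(\R)$ with value $\omega$ on $Y_\omega$ extends to a locally constant function on the manifold $Y^{\mathrm{sm}}(\R)$. It now suffices to prove that $F(\R)$ is connected.

By the unibranch hypothesis and Zariski's main theorem, $F$ is connected. The fibers over orbits of codimension two have dimension at most one, since their $G$ saturations are not dense in $Y$. As $\wt\caO$ has rational singularities \cite{P}, the structure sheaf of $F$ has no first cohomology. So $F$ is a point or a tree of projective lines. Two real points of the tree are joined by a unique shortest chain of lines. By uniqueness, conjugation preserves each line of the chain and fixes each point where consecutive lines meet. Each of these lines has a real point, so its real locus is a circle. These circles connect the two given points.
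\qed

\section{applications to irreducible representations}\label{s:real}

We now show that the bound on associated varieties given by the last two sections is attained.

\begin{theorem}\label{t:real}
Let $(P,\caO_L)$ be a resolving datum for $\caO$, and suppose $\caO_L$ is special. Then every fiber of $b$ is the vertex set of the associated graph of an irreducible $(\frg,K)$-module.
\end{theorem}

Together with Corollary \ref{c:ntw} and Theorem \ref{t:graph}(c), this gives the following parametrization.

\begin{cor}\label{c:max}
Suppose in addition that $\ol\caO$ is unibranch in codimension two. Among the associated varieties of irreducible modules attached to $\caO$, the maximal ones are in bijection with the real forms of $\caO_L$. Each of the others lies in exactly one maximal one.
\end{cor}

The main step is the next proposition. It is familiar to experts in the circle of ideas of \cite{BV2,Ro}, and we derive it from the conormal variety.

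\begin{prop}\label{p:special}
If $\caO$ is special, every $K$ orbit $\caO_K\subset\caO\cap\frs$ lies in the associated variety of an irreducible module attached to $\caO$.
\end{prop}

\noindent{\bf Proof.}
Let $\caB$ be the full flag variety and $W$ the Weyl group. For $Q\in K\bs\caB$, let $\Phi(Q)$ be the dense $K$ orbit in the moment map image of $T^*_Q\caB$. Let $\caG$ be the complexified Grothendieck group of $(\frg,K)$-modules of finite length with trivial infinitesimal character, on which $W$ acts by coherent continuation. The characteristic cycle map
\[
\mathrm{CC}\;:\;\caG\lra\bigoplus_{Q\in K\bs\caB}\C\,[\ol{T^*_Q\caB}]
\]
is $W$ equivariant \cite{T}. It is surjective, because the cycles of the modules given by trivial local systems are unitriangular in the displayed basis.

We use Rossmann's theorem \cite{Ro}, as in \cite[Section 2]{CNT}. The classes with $\Phi(Q)\subset\ol{\caO_K}$ span a $W$-submodule. Its quotient by the span of those with $\Phi(Q)\ne\caO_K$ is the space of invariants of the centralizer in $K$ of $\xi\in\caO_K$, acting on the top homology of the Springer fiber over $\xi$. This space contains the invariants of the centralizer in $G$, which form the irreducible Springer representation $\sigma$ of $\caO$. So there is a $\sigma$-isotypic $v\in\caG$ whose cycle involves some $Q$ with $\Phi(Q)=\caO_K$. Some irreducible $X$ occurring in $v$ then has $T^*_Q\caB$ in its characteristic variety. The moment map carries that variety onto $\AV(X)$ \cite{BB}, so $\caO_K\subset\AV(X)$.

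It remains to see that the variety of $\Ann X$ lies in $\ol\caO$. Let $U_0$ be the quotient of $\U(\frg)$ at the trivial infinitesimal character. Let $\caH$ be the complexified Grothendieck group of Harish-Chandra $U_0$-bimodules. It is the regular representation of $W\times W$ \cite{BG}. The simple bimodules with variety in $\ol\caO$ span a $W\times W$-submodule $\caH_\caO$. Since $\caO$ is special, $\sigma$ occurs in $\caH_\caO$ for the left action, as the Goldie rank representation of a primitive ideal with variety $\ol\caO$ \cite{BV2,J}. The $\sigma$-isotypic part of $\caH$ is irreducible under $W\times W$, so it lies in $\caH_\caO$.

The algebra $U_0$ has finite global dimension. So the alternating sum of the functors $\Tor_i^{U_0}$ defines a pairing $\star:\caH\times\caG\to\caG$. It commutes with tensoring on the left by finite-dimensional modules, hence with the left action of $W$. If $e\in\C[W]$ is the central idempotent of $\sigma$, then
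\[
v=e\cdot([U_0]\star v)=(e\cdot[U_0])\star v\in\caH_\caO\star\caG.
\]
The left annihilator of a bimodule kills all of its Tor groups. So every irreducible module occurring in $v$ has an annihilator with variety in $\ol\caO$.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{t:real}.}
By \cite{SV}, the wave front set and the associated variety of an irreducible representation correspond under the Kostant--Sekiguchi correspondence. Let $\omega$ be a real form of $\caO_L$. Proposition \ref{p:special}, applied to $L$, gives an irreducible representation $\pi$ of $L_\R$ attached to $\caO_L$ whose wave front set contains $\omega$. By condition (iii) and Corollary \ref{c:irr}, this wave front set is exactly $\ol\omega$.

Twist $\pi$ by a character of the split component of $L_\R$, and induce from $P_\R$ to $G_\R$. For a generic character the result is irreducible \cite{SpV,Re}. Its wave front set is the closure of $G_\R\cdot(\omega+\fru_\R)$ \cite{BV1,B}. The real forms of $\caO$ in this set are those of $b^{-1}(\omega)$.
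\qed

\section{examples}\label{s:ex}

\begin{example}[{\bf Even orbits}]
Suppose $\caO$ is even and meets $\frg_\R$. The Jacobson--Morozov parabolic $P$ of a real point is defined over $\R$, and $T^*\caP\to\ol\caO$ is birational. So $(P,0)$ is a resolving datum, and $b$ has a single fiber. Hence $\Gamma_K(\caO)$ is connected, and the whole graph is the associated graph of an irreducible module. This extends the connectedness theorem of \cite{NTW} to all types, with no assumption of normality. For instance, it applies to the three $K$ orbits over $\mathrm F_4(a_3)$ in split $\mathrm F_4$ discussed in \cite[Section 5]{CNT}.
\end{example}

\begin{example}[{\bf Rigid orbits}]
If $\caO$ is birationally rigid, then $W_0$ is trivial and Corollary \ref{c:irr} applies. Every irreducible module attached to $\caO$ therefore has a single vertex in its associated graph. This includes the rigid orbits of exceptional groups whose closures contain an orbit of codimension two, where the hypothesis of Vogan's criterion can fail.
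\end{example}

\begin{example}[{\bf Symplectic groups}]
Let $G_\R=\Sp(2n,\R)$ and let $\caO$ have partition $\lambda$. Remove pairs of equal columns, of heights $k_1,\dots,k_r$, until the remaining partition $\lambda^\circ$ of $2m$ has distinct columns. Take
\[
L=\GL(k_1)\times\dots\times\GL(k_r)\times\Sp(2m),
\]
and let $\caO_L$ be the orbit with partition $\lambda^\circ$ in the last factor. By \cite{N1}, conditions (ii) and (iii) hold, so this is a resolving datum. If $m_i$ is the multiplicity of $i$ in $\lambda^\circ$, then \cite[Theorem 9.3.5]{CM} shows that $b$ has
\[
\prod_{i\text{ even}}(m_i+1)
\]
fibers. A symplectic partition is special when its transpose is symplectic, and removing two equal columns does not affect this condition. So if $\caO$ is special, every fiber is realized by an irreducible module.

For example, $\lambda=(4,2,1,1)$ is special, has four real forms, and has normal closure \cite{KP}. Here $\lambda^\circ=(2,2,1,1)$ has three real forms. By Corollary \ref{c:max} there are exactly three maximal associated varieties, two irreducible and one with two components.
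\end{example}

\begin{example}\label{e:fail}
Let $G_\R=\mathrm{SO}(p,q)$ with $p,q\ge4$ and $p+q$ odd, and let $\caO$ be the minimal orbit. It meets $\frg_\R$ and is rigid, so $(G,\caO)$ is a resolving datum. It is not special, and Vogan \cite{V1} showed that no irreducible module is attached to it. So the hypothesis on $\caO_L$ in Theorem \ref{t:real} cannot simply be omitted.
\end{example}

\end{document}
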